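\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathbb{D}}
\def\H{\mathbb{H}}
\def\distr{{\rm distr}}
\def\eps{\varepsilon}

\begin{document}

\title{On the almost eigenvectors of random regular graphs\\ at all eigenvalues and without moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\geq 3$. We call a vector on a random $d$-regular graph an almost eigenvector in measure if it satisfies the eigenvector equation with a small error at all but a small fraction of the vertices. No bound is imposed on its norm, or on the error at the remaining vertices. We find all possible local distributions of such vectors, for every eigenvalue $\lambda$. For real $|\lambda|\leq 2\sqrt{d-1}$ only the multiples of the Gaussian wave occur, so the finite variance hypothesis in the theorem of Backhausz and Szegedy can be dropped. For all other real or complex $\lambda$ the local distributions form an explicit family of semistable processes, whose index is determined by $\lambda$, and every member of the family occurs. The classification holds with exponentially high probability, and it survives arbitrary changes in a small fraction of the rows of the adjacency matrix. The proof combines a tail bound coming from expansion with a rematching argument and an entropy inequality.
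\end{abstract}

\section{Introduction}

Let $d\geq 3$ be fixed and let $A$ be the adjacency matrix of a uniformly random $d$-regular graph $G$ on $n$ vertices. Locally $G$ looks like the infinite $d$-regular tree $T_d$, whose spectrum is the interval $I=[-2\sqrt{d-1},2\sqrt{d-1}]$. Friedman's theorem \cite{Fr} places the nontrivial eigenvalues of $A$ within $o(1)$ of $I$. Backhausz and Szegedy \cite{BS} proved the following rigidity theorem for eigenvectors. If $v$ is a unit vector with entry sum $0$ and $\|Av-\lambda v\|_2$ is small, then the values of $\sqrt n v$ around a random vertex are close in distribution to $\sigma\Psi_\lambda$ for some $0\leq\sigma\leq1$. Here $\Psi_\lambda$ is the Gaussian wave on $T_d$ \cite{El}. For exact eigenvectors, $\sigma=1$ was later proved at the spectral edge by He, Huang and Yau \cite{HHY} and in the bulk by He, Huang and Wang \cite{HHW}. Dembo and McKenzie \cite{DM} extended the characterization of the Gaussian wave to trees of finite cone type.

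All these results are about $\ell^2$, and this limits them in two ways. If a few entries carry the norm of $v$, then the theorem of \cite{BS} gives $\sigma=0$ and does not describe the other entries at their own scale. Moreover, nontrivial eigenvalues outside $I$ cannot appear. Yet many natural vectors solve the eigenvector equation at nearly every vertex, with $\lambda$ anywhere. Examples are the columns of the resolvent, harmonic functions with values prescribed on a small set, and the eigenvectors of a graph in which a few edges have been altered.

We remove both limitations. We only assume that the equation holds approximately at most vertices, and we normalize the vector by a quantile of its entries. For $\lambda\in I$ the local distribution is still a Gaussian wave. For $\lambda\notin I$ there is a different but equally rigid answer. Let $\mu$ be the larger root of $\mu^2-\lambda\mu+d-1=0$. Then the entry distribution approximately solves the distributional equation
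\begin{equation}\label{fixed}
Y_1+Y_2+\dots+Y_{d-1}\ \stackrel{\rm law}{=}\ \mu Y_1\qquad(Y_i\text{ independent and identically distributed}).
\end{equation}
Thus it is close to a semistable law, and this law determines the joint distribution in neighborhoods as well. Every solution of \eqref{fixed} occurs. For instance, there are almost harmonic functions on $G$ with Cauchy distributed values. In the language of graph limits, we classify the typical eigenvector processes on $T_d$ with no integrability assumption. They are exactly the eigenvector processes that are weak limits of factor of i.i.d.\ processes. Stable fields on trees were studied by Sarkar and Roy \cite{SR}, and their field generated by the boundary action of a free group is essentially the symmetric stable member of our family.

The proof has three parts. First, the expansion of small sets forces every typical eigenvector process to have a polynomial tail. Second, for $\lambda\notin I$ we cut a small fraction of the edges and rematch them at random. Certain linear combinations of the entries on the two sides of a cut edge can be recovered from the cut graph and a very short code. A union bound over the codes shows that the two sides are independent. Resampling of edges is a standard tool for random regular graphs (see \cite{BHY}); the code is what lets us treat all vectors at once. Third, for $\lambda\in I$ we show that the variance is finite, after which the theorem of \cite{BS} applies. This part follows the star--edge entropy and heat flow strategy of \cite{BS}, with noise built from the resolvent as in \cite{DM,HHW}. Those papers need second moments, so we prove the required inequality and its equality case here.

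Like the theorem of \cite{BS}, our theorem is qualitative: we give no rate of convergence. We also do not treat the joint distribution of several vectors.

{\bf Outline of the paper.} Chapter \ref{ch:main} states the results for finite graphs and Chapter \ref{ch:prelim} collects standard facts. Chapter \ref{ch:tree} constructs the semistable waves. Chapter \ref{ch:typ} contains the tail bound and reduces the main theorem to a statement on the tree. Chapter \ref{ch:cut} settles the case $\lambda\notin I$. Chapters \ref{ch:entr} and \ref{ch:heat} settle the case $\lambda\in I$ and complete the proof.

\section{The main theorem}\label{ch:main}

We begin with a form that concerns only the distribution of a random entry. Throughout, $q=d-1$ and $dn$ is even.

\begin{definition}
A vector $v\in\C^n$ is a $\delta$-almost eigenvector in measure with eigenvalue $\lambda$ if $|(Av-\lambda v)_u|\leq\delta$ holds for all but at most $\delta n$ vertices $u$.
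\end{definition}

For $\lambda\in\C\setminus I$ there is a unique $\mu$ with
\[\lambda=\mu+q/\mu,\qquad |\mu|>\sqrt q .\]
Put $\alpha=\log q/\log|\mu|\in(0,2)$, and let $\mathcal S_\lambda$ be the set of probability distributions on $\C$ that solve \eqref{fixed}. If $\lambda$ is real, then so is $\mu$, and $\mathcal S_\lambda$ contains the laws on $\R$ with characteristic functions
\[\exp(-|s|^\alpha)\qquad\text{and}\qquad\exp\Big(-\sum_{k\in\mathbb Z}q^{-k}\big(1-\cos(\mu^ks)\big)\Big).\]
The first is stable and the second is not. For every $\lambda\notin I$, the set $\mathcal S_\lambda$ contains the rotation invariant $\alpha$-stable laws on $\C$.

\begin{theorem}[Weak form]\label{weak}
For every $\lambda\in\R$ and $\eps>0$ there is $\delta>0$ such that the following holds with probability tending to $1$. Let $v\in\R^n$ be any $\delta$-almost eigenvector in measure with eigenvalue $\lambda$, such that the median of $|v|$ is at most $1$. Then the entry distribution of $v$ is within bounded Lipschitz distance $\eps$ of a centered, possibly degenerate, Gaussian law if $\lambda\in I$, and of a member of $\mathcal S_\lambda$ if $\lambda\notin I$.
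\end{theorem}

For the strong form, let $V_d$ be the vertex set of $T_d$ and fix a root $o$. As in \cite{BS}, $\distr^*(v,G)$ is the law of $v\circ\phi\in\C^{V_d}$, where $\phi:T_d\to G$ is a uniformly random covering map. We metrize weak convergence on $\C^{V_d}$ by $m=\sum_{r\geq0}2^{-r}m_r$, where $m_r$ is the bounded Lipschitz distance of the marginals on the ball of radius $r$ around $o$.

An \emph{eigenvector process} with eigenvalue $\lambda$ is an ${\rm Aut}(T_d)$-invariant process $X=(X_u)_{u\in V_d}$ with $\sum_{w\sim u}X_w=\lambda X_u$ almost surely. Unlike \cite{BS}, we require no moments. For $\lambda\in I$, the Gaussian wave $\Psi_\lambda$ is the unique real Gaussian eigenvector process of variance $1$ \cite{El}. For $\lambda\notin I$ we attach to each directed edge $uw$ the \emph{message}
\[Y_{uw}=X_w-X_u/\mu .\]

\begin{definition}
For $\lambda\in I$, a $\lambda$-wave is a process $\sigma\Psi_\lambda$ with $\sigma\geq0$. For $\lambda\in\C\setminus I$, a $\lambda$-wave is an eigenvector process with eigenvalue $\lambda$ such that, for every $k\geq0$, the messages on the edges leading from distance $k$ to distance $k+1$ from $o$ are independent.
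\end{definition}

We call the waves of the second kind \emph{semistable}. By Proposition \ref{construct} they are in bijection with $\mathcal S_\lambda$.

\begin{theorem}[Main theorem]\label{main}
Let either $\K=\R$ and $\mathcal L\subset\R$ be compact, or $\K=\C$ and $\mathcal L\subset\C\setminus I$ be compact. For every $\eps>0$ there are $\delta,c,n_0>0$ such that for $n\geq n_0$ the following holds with probability at least $1-e^{-cn}$. Let $v\in\K^n$ be any $\delta$-almost eigenvector in measure with an eigenvalue $\lambda\in\mathcal L$, and suppose that at least $\eps n$ entries of $v$ have modulus at most $1$. Then
\begin{enumerate}
\item[(a)] at most $\eps n$ entries of $v$ have modulus greater than $1/\delta$;
\item[(b)] $\distr^*(v,G)$ is within distance $\eps$ of a $\K$-valued $\lambda'$-wave, for some $\lambda'\in\mathcal L$ with $|\lambda'-\lambda|\leq\eps$.
\end{enumerate}
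Conversely, let $X$ be a $\K$-valued $\lambda$-wave and let $\delta>0$. With probability tending to $1$ there is a $\delta$-almost eigenvector in measure $v\in\K^n$ with eigenvalue $\lambda$ such that $\distr^*(v,G)$ is within distance $\delta$ of $X$.
\end{theorem}

The choice $\mathcal L=\{\lambda\}$ gives $\lambda'=\lambda$, and Theorem \ref{weak} follows (see Proposition \ref{construct}). The condition on the small entries only fixes the scale. By Markov's inequality, if $\|v\|_p=1$ and $\|Av-\lambda v\|_p$ is small enough for some $p>0$, then $(n/2)^{1/p}v$ satisfies the hypotheses with $\eps\leq1/2$. The setting of \cite{BS} is the case $p=2$.

\begin{corollary}
Let $\eps<1/2$. On the event of Theorem \ref{main} the following holds for every matrix $H$ that differs from $A$ in at most $\delta n$ rows, and every eigenvector $v\in\K^n$ of $H$ with eigenvalue in $\mathcal L$. Either all but $\eps n$ entries of $v$ are zero, or the median $M$ of $|v|$ is positive and $v/M$ satisfies (a) and (b).
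\end{corollary}

\begin{proof}
Every multiple of $v$ is a $\delta$-almost eigenvector in measure of $A$. If at least $\eps n$ entries vanish, apply (a) to arbitrarily large multiples of $v$. Otherwise $M>0$ and the theorem applies to $v/M$.
\end{proof}

\section{Preliminaries}\label{ch:prelim}

\subsubsection*{Random regular graphs}

In the configuration model every vertex carries $d$ half-edges, and these are paired by a uniformly random perfect matching $\pi$. We write $u(h)$ for the vertex of the half-edge $h$. The resulting graph is simple with probability bounded away from $0$, and conditioned on this it is uniform \cite{Wo}. We use the following inequality \cite[Theorem 2.19]{Wo}. Let $Z$ be a function of a uniform perfect matching of $N$ points, which changes by at most $b$ when two pairs are replaced by two other pairs on the same four points. Then
\begin{equation}\label{azuma}
\P(|Z-\E Z|\geq t)\leq 2\exp\big(-t^2/(Nb^2)\big).
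\end{equation}

\begin{lemma}\label{blowup}
For every $s>0$ there is $c>0$ with the following property. Let $\mathcal G_n$ be sets of $d$-regular graphs on $[n]$ whose probabilities are bounded away from $0$. Then for large $n$, with probability at least $1-e^{-cn}$, the graph $G$ differs from a member of $\mathcal G_n$ in at most $sn$ edges.
\end{lemma}

\begin{proof}
In the configuration model, let $Z$ be the least number of edges in which the graph differs from a member of $\mathcal G_n$. Then \eqref{azuma} holds with $b=4$. As $\P(Z=0)$ is bounded away from $0$, we get $\E Z=O(\sqrt n)$. Apply \eqref{azuma} again and condition on simplicity.
\end{proof}

If $G$ and $G'$ differ in at most $sn$ edges, then the marginals of $\distr^*(v,G)$ and $\distr^*(v,G')$ on a ball of radius $r$ differ by $O_r(s)$ in total variation. Hence
\begin{equation}\label{cont}
m\big(\distr^*(v,G),\distr^*(v,G')\big)\to0\quad\text{as }s\to0,\text{ uniformly in }n,G,G',v.
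\end{equation}

The following properties hold with probability tending to $1$.
\begin{enumerate}
\item[(R1)] For each fixed $r$, only $o(n)$ vertices lie on cycles of length at most $r$. In particular the empirical spectral distribution converges to the Kesten--McKay measure $\rho$.
\item[(R2)] The spectrum of $A$ on the vectors with entry sum $0$ lies within $o(1)$ of $I$ \cite{Fr}.
\item[(R3)] Every set $S$ of at most $d\theta n$ vertices spans at most $(1+\frac1{2d+4})|S|$ edges. Here $\theta=\theta(d)>0$ is a constant \cite[Theorem 4.16]{HLW}.
\end{enumerate}

\subsubsection*{The resolvent of the tree}

Let $A_T$ be the adjacency operator of $T_d$. Its spectral measure at a vertex is $\rho$. The density of $\rho$ is positive inside $I$ and vanishes like a square root at the endpoints. For $\lambda\notin I$, direct substitution shows that
\begin{equation}\label{green}
(\lambda-A_T)^{-1}(u,w)=\frac{\mu^{-{\rm dist}(u,w)}}{\mu-\mu^{-1}} .
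\end{equation}
Taking $u=w$ and integrating in $\lambda$ from infinity gives
\[\int\log|y-\lambda|\,d\rho(y)=\log|\mu|-\frac{d-2}{2}\log|1-\mu^{-2}|.\]
If $|\mu|=\sqrt q$, then $|1-\mu^{-2}|^2=(d^2-\lambda^2)/q^2$. So for $\lambda\in I$ we have
\begin{equation}\label{logpot}
\lim_{\eta\downarrow0}\int\log|y-\lambda-i\eta|\,d\rho(y)=\frac12\log q-\frac{d-2}{4}\log\frac{d^2-\lambda^2}{q^2}.
\end{equation}

\section{Semistable waves on the tree}\label{ch:tree}

In this chapter $\lambda\notin I$. The \emph{children} of a directed edge $uw$ are the $q$ edges $ww'$ with $w'\neq u$. Its descendants in generation $l$ are said to be \emph{$l$ steps ahead} of it. Passing to messages is the familiar way to turn eigenvectors into eigenvectors of the non-backtracking operator (see e.g.\ \cite{AS}). For any function $X$ on $V_d$ we have
\[\sum_{w'\sim w,\,w'\neq u}Y_{ww'}-\mu Y_{uw}=\sum_{w'\sim w}X_{w'}-\lambda X_w,\qquad Y_{uw}+\mu Y_{wu}=(\mu-\mu^{-1})X_u .\]
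Hence a solution of the eigenvector equation satisfies
\begin{equation}\label{rec}
\mu Y_e=\sum_{e'\text{ child of }e}Y_{e'},\qquad X_u=\frac1{\mu-\mu^{-1}}\sum_{w\sim u}Y_{uw}.
\end{equation}
Conversely, if a system $(Y_e)$ satisfies the first equation at every directed edge, then the second defines a solution whose messages are the $Y_e$.

\begin{proposition}\label{construct}
The messages of a $\lambda$-wave have a common law $\nu\in\mathcal S_\lambda$, and every $\nu\in\mathcal S_\lambda$ belongs to exactly one $\lambda$-wave $X$. This wave is a weak limit of block factor of i.i.d.\ processes. The law of $X_o$ is in $\mathcal S_\lambda$, and it is either a point mass or has no atoms.
\end{proposition}

\begin{proof}
By invariance and \eqref{rec}, the messages have a common law $\nu\in\mathcal S_\lambda$. The outward messages at distance $k$ determine, by \eqref{rec}, all outward messages closer to the root, and then the values of $X$ up to distance $k+1$. So $\nu$ determines the wave.

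Given $\nu\in\mathcal S_\lambda$, put independent variables $\zeta_e$ with law $\nu$ on the directed edges. Let $S_l(e)$ be $\mu^{-l}$ times the sum of $\zeta_{e'}$ over the $q^l$ edges $e'$ that are $l$ steps ahead of $e$. For fixed $e$ the variables $S_0(e),S_1(e),\dots$ are independent and have law $\nu$. Hence
\[Y^{(j)}_e=\mu^{-j}\sum_{l=0}^{q^j-1}S_l(e)\]
has law $\nu$ as well. These variables are independent on the outward edges at any given distance from $o$. Furthermore
\[Y^{(j)}_e-\mu^{-1}\sum_{e'\text{ child of }e}Y^{(j)}_{e'}=\mu^{-j}\big(S_0(e)-S_{q^j}(e)\big),\]
which tends to $0$ in probability. The invariant systems $Y^{(j)}$ are tight, and any subsequential limit is the message system of a $\lambda$-wave with message law $\nu$. This wave is the limit of the block factors obtained from $Y^{(j)}$ by the second formula of \eqref{rec}.

The law of $X_o$ is a rescaling of $\nu^{*d}$, so it solves \eqref{fixed}. If $\nu$ is not a point mass, then the largest atom of $\nu^{*N}$ tends to $0$ as $N\to\infty$, by the Kolmogorov--Rogozin inequality \cite{Pe}. Since $\nu^{*q^j}$ is a rescaling of $\nu$, neither $\nu$ nor $\nu^{*d}$ has atoms.
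\end{proof}

For $\lambda\in I$ the Gaussian wave is also a weak limit of factor of i.i.d.\ processes \cite[Theorem 4]{CGHV}. Such limits can be approximated by block factors, and a block factor can be run as a local algorithm on any graph sequence satisfying (R1) (see \cite{BS2,Ly}). So for every weak limit $X$ of factor of i.i.d.\ processes, and in particular for every wave,
\begin{equation}\label{approx}
\inf_v\, m\big(\distr^*(v,G),X\big)\to0\quad\text{in probability}.
\end{equation}
If $X$ is an eigenvector process and $\distr^*(v,G)$ is close enough to $X$, then $v$ is a $\delta$-almost eigenvector in measure. This proves the converse part of Theorem \ref{main}.

\section{Typical processes and the classification on the tree}\label{ch:typ}

We call an invariant process $X$ \emph{typical} if \eqref{approx} holds along some infinite set of values of $n$. By the Borel--Cantelli lemma this agrees with the definition in \cite{BS}. The limiting form of the main theorem of \cite{BS} reads as follows.

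\begin{quote}
{\bf Theorem A} \cite{BS}. \emph{A real typical eigenvector process with mean $0$ and variance $1$ has eigenvalue $\lambda\in I$ and is equal in law to $\Psi_\lambda$.}
\end{quote}

Our theorem takes the following form.

\begin{theorem}[Limiting form]\label{limit}
Let $X$ be an eigenvector process with eigenvalue $\lambda\in\C$, real-valued if $\lambda\in I$. The following are equivalent: $X$ is typical; $X$ is a weak limit of factor of i.i.d.\ processes; $X$ is a $\lambda$-wave.
\end{theorem}

A nondegenerate semistable law of index $\alpha<2$ has a finite $p$-th moment exactly when $p<\alpha$ \cite[Example 25.10]{Sa}. So the bound $|\lambda|\leq2\sqrt q$ in Theorem A is the endpoint of a family of sharp bounds.

\begin{corollary}
Let $0<p<2$ and $\lambda\in\R$. A nonconstant real typical eigenvector process with eigenvalue $\lambda$ and finite $p$-th moment exists if and only if $|\lambda|<q^{1/p}+q^{1-1/p}$.
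\end{corollary}

In this chapter we show that Theorem \ref{limit} implies Theorem \ref{main}. We need a tail bound, which will also be the starting point for Theorem \ref{limit}.

\begin{lemma}\label{tail}
Let $G$ satisfy (R3) and let $|\lambda|\leq L$. Put $a=1+\frac1{2d+2}$ and $b=2(q+L)$. Suppose that $|Av-\lambda v|\leq1$ outside a vertex set $E$, and that $|v|>1$ on at most $\theta n$ vertices. Then for every $j\geq0$,
\[\#\{u:|v_u|>b^j\}\leq a^{-j}\theta n+2|E|.\]
\end{lemma}

\begin{proof}
Let $S_j=\{u:|v_u|>b^j\}$. Fix $j\geq1$ and write $S=S_j$. Let $N_1$ and $N_2$ be the sets of vertices outside $S$ with exactly one and with at least two neighbors in $S$. Let $e_1$ be the number of edges inside $S$, and $e_2$ the number of edges between $S$ and $N_2$. Then $|N_2|\leq e_2/2\leq d|S|/2$, so (R3) applies to $S\cup N_2$ and gives
\[e_1+e_2\leq|S|+\frac{e_2}2+\frac{(1+d/2)|S|}{2d+4}.\]
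Thus $2e_1+e_2\leq\frac52|S|$, and $|N_1|=d|S|-2e_1-e_2\geq|S|/2$.

Take $w\in N_1\setminus E$, and let $M$ be the maximum of $|v|$ over $w$ and its $q$ neighbors outside $S$. The eigenvector equation at $w$ gives $b^j<1+(q+L)M$, so $M>b^{j-1}$. Hence the closed neighborhood of $w$ meets $S_{j-1}\setminus S_j$. Every vertex lies in $d+1$ closed neighborhoods, and therefore
\[|S_{j-1}|\geq|S_j|+\frac{|S_j|/2-|E|}{d+1}.\]
This says that $|S_{j-1}|-2|E|\geq a(|S_j|-2|E|)$, and the lemma follows by iteration.
\end{proof}

\begin{corollary}\label{moment}
Every typical eigenvector process satisfies $\E|X_o|^\beta<\infty$ for some $\beta>0$.
\end{corollary}

\begin{proof}
Rescale so that $\P(|X_o|\geq1)<\theta$. Apply Lemma \ref{tail} to approximating vectors, for which $|E|=o(n)$. In the limit, $\P(|X_o|>b^j)\leq a^{-j}$.
\end{proof}

\begin{proposition}\label{reduction}
Theorem \ref{limit} implies Theorem \ref{main}.
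\end{proposition}

\begin{proof}
We first prove the direct statement with probability $1/2$ in place of $1-e^{-cn}$. Suppose that it fails for some $\eps$. Then there are $n_k\to\infty$ and $\delta_k\to0$ such that, with probability at least $1/3$, the graph on $n_k$ vertices satisfies (R3) and has a \emph{bad pair} $(\lambda,v)$. This means a pair that satisfies the hypotheses with $\delta=\delta_k$ but violates (a) or (b). Choose one bad pair for each such graph. Let $s\geq1$ be the least number such that at most $\theta n_k$ entries of $v$ exceed $s$ in modulus, and form the triple
\[\big(\lambda,\ 1/s,\ \distr^*(v/s,G)\big).\]
By Lemma \ref{tail} the laws $\distr^*(v/s,G)$ form a tight family, so all these triples lie in a compact set. Pass to a subsequence along which the distribution of the triple, conditioned on being defined, converges. Let $(\lambda',\sigma,X)$ be a point in the support of the limit.

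Every neighborhood of this point contains the triple with probability bounded away from $0$. By Lemma \ref{blowup} and \eqref{cont}, $X$ is typical. There is also a sequence of bad pairs, with $k\to\infty$, whose triples converge to $(\lambda',\sigma,X)$. So $X$ is a $\K$-valued eigenvector process with eigenvalue $\lambda'\in\mathcal L$, and by Theorem \ref{limit} it is a $\lambda'$-wave.

If $\sigma>0$, then along this sequence $\distr^*(v,G)$ converges to the wave $X/\sigma$. So (a) and (b) eventually hold, which is a contradiction. If $\sigma=0$, then $s\to\infty$. The hypothesis on the small entries gives $\P(X_o=0)\geq\eps$, and the minimality of $s$ gives $\P(|X_o|\geq1)\geq\theta$. This is impossible, because the marginal of a wave is a point mass or has no atoms.

To get the exponential bound, let $\mathcal G_n$ be the set of graphs for which the statement holds with parameters $(\eps/2,\delta)$, where $\delta$ is chosen so that $\P(\mathcal G_n)\geq1/2$ for large $n$. Choose $s\leq\delta/4$ so small that the distance in \eqref{cont} is at most $\eps/2$. If $G$ differs from $G'\in\mathcal G_n$ in at most $sn$ edges, then every $\delta/2$-almost eigenvector in measure of $G$ is a $\delta$-almost eigenvector in measure of $G'$. So the statement holds for $G$ with parameters $(\eps,\delta/2)$. Lemma \ref{blowup} finishes the proof.
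\end{proof}

We record a convention for the next two chapters. Let $[z]_K=z\min(1,K/|z|)$ denote truncation at level $K$. If $X$ is typical, then along an infinite set of values of $n$ there are sets $\Omega_n$ of graphs with $\P(\Omega_n)\to1$, and vectors $x(G)$ for $G\in\Omega_n$, such that
\begin{equation}\label{omega}
\|x(G)\|_\infty\leq K,\qquad\distr^*(x(G),G)\to[X]_K\quad\text{uniformly over }\Omega_n .
\end{equation}
We may assume that (R1) and (R2) hold uniformly over $\Omega_n$, and that $x(G)$ is real if $X$ is real.

\section{Independence across an edge}\label{ch:cut}

The goal of this chapter is the following theorem.

\begin{theorem}\label{indep}
Let $X$ be a typical eigenvector process with eigenvalue $\lambda\in\C\setminus I$. For every edge $uw$, the message on $uw$ and those ahead of it are jointly independent of the message on $wu$ and those ahead of it. Consequently $X$ is a $\lambda$-wave.
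\end{theorem}

The last claim follows from the first. If $e$ is one of the outward edges at distance $k$ from $o$, then all the others lie ahead of the reversal of $e$. So each of these messages is independent of the collection of all the others.

We work in the configuration model. Fix $j\geq1$, and a closed interval $I'$ that contains $I$ in its interior and does not contain $\lambda$. Let $F$ be the set of half-edges of some edges of a matching $\pi$, which we call the \emph{cut edges}, and put $N=|F|$. The \emph{cut graph} $\Gamma$ consists of the set $F$ and the restriction of $\pi$ to the other half-edges.

For $h\in F$ and $x\in\C^n$ we define $M_h(x)\in\C^{q^j}$. Suppose that the ball of radius $j$ around $u(h)$ in $\Gamma$ is a complete $q$-ary tree of depth $j$. Then $M_h(x)$ lists the messages $x_w-x_u/\mu$ on the edges $uw$ that lead to its leaves, in the order given by the labels of the half-edges. Otherwise $M_h(x)=0$. Note that $M_h(x)$ is linear in $x$ and depends on $\pi$ only through $\Gamma$. We call $h$ \emph{$R$-isolated} if, in the uncut graph, the $R$-neighborhood of the edge $\{h,\pi h\}$ is a tree and meets no other cut edge.

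Let $\langle z\rangle\in\mathbb Z[i]$ be obtained by rounding the real and imaginary parts of $z$ towards $0$. Then $|\langle z\rangle|\leq|z|$, and $\langle z\rangle=\langle z'\rangle$ implies $|z-z'|\leq3$. Given $T\geq1$ and $\tau>0$, the \emph{code} of $(\pi,F,x)$ has three parts:
\[\Big(\big\langle x_{u(h)}/T\big\rangle,\big\langle x_{u(\pi h)}/T\big\rangle\Big)_{h\in F},\qquad\big(\langle r_u/\tau\rangle\big)_{u\in[n]},\qquad\Big\langle\sum_ux_u\Big\rangle,\]
where $r=(\lambda-A)x$. We will take $T$ large, so the code holds very little information about the entries at the cut. Still, together with $\Gamma$ it nearly determines the messages.

\begin{lemma}\label{decode}
There is $C_0=C_0(d,\lambda,I',j)$ such that for every $\kappa\in(0,1)$ there are $R>j$ and $\tau_0>0$ with the following property for large $n$. Let $\pi,\pi^*$ be matchings with the same cut graph, and suppose that the spectrum of the adjacency matrix $A$ of $\pi$ on the vectors with entry sum $0$ lies in $I'$. Suppose that $(\pi,F,x)$ and $(\pi^*,F,x^*)$ have the same code, and that $\tau\leq\tau_0\sqrt{N/n}$. Then
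\[\sum_h\|M_h(x)-M_h(x^*)\|_1\leq C_0\kappa TN,\]
where $h$ runs over the half-edges in $F$ that are $R$-isolated for $\pi$.
\end{lemma}

\begin{proof}
The implied constants depend only on $d,\lambda,I',j$. Choose a polynomial $p$ with $|1-p(y)(\lambda-y)|\leq\kappa$ on $I'$. Put
\[R=\deg p+j+1,\qquad\tau_0=\kappa\Big/\Big(1+\max_{[-d,d]}|p|\Big).\]
Let $A^*$ be the adjacency matrix of $\pi^*$, let $r^*=(\lambda-A^*)x^*$ and let $D=x-x^*$. Then
\[(\lambda-A)D=r-r^*+f,\qquad f_u=\sum_{h\in F,\ u(h)=u}\big(x^*_{u(\pi h)}-x^*_{u(\pi^*h)}\big).\]
By the first part of the code, both $x^*_{u(\pi h)}$ and $x^*_{u(\pi^*h)}$ are within $3T$ of $x_{u(\pi h)}$. So $\|f\|_\infty=O(T)$ and $\|f\|_2=O(T\sqrt N)$. The second part gives $\|r-r^*\|_2\leq3\tau\sqrt n\leq3\tau_0\sqrt N$. Write $D=D_0+D_1$, where $D_0$ has entry sum $0$ and $D_1$ is constant. The third part of the code gives $\|D_1\|_2\leq3/\sqrt n$, and the spectral assumption gives $\|D_0\|_2=O(T\sqrt N)$. Therefore the vector
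\[D'=D-p(A)f=p(A)(r-r^*)+\big(1-p(A)(\lambda-A)\big)D\]
satisfies $\|D'\|_2=O(\kappa T\sqrt N)$ for large $n$. Each vertex is involved in $O(1)$ of the vectors $M_h$. By the Cauchy--Schwarz inequality, $\sum_{h\in F}\|M_h(D')\|_1=O(\kappa TN)$.

It remains to show that $\|M_h(p(A)f)\|_1=O(\kappa T)$ if $h$ is $R$-isolated. Let $u,u'$ be the endpoints of the edge $\{h,\pi h\}$. Within distance $j$ of $u$, the vector $p(A)f$ agrees with the function $p(A_T)(f_u\delta_u+f_{u'}\delta_{u'})$ on the tree. Replacing $p(A_T)$ by $(\lambda-A_T)^{-1}$ changes each value by $O(\kappa T)$. By \eqref{green}, the message of $(\lambda-A_T)^{-1}\delta_u$ vanishes on every edge directed away from $u$, and likewise for $u'$. All the edges in $M_h$ are directed away from both $u$ and $u'$.
\end{proof}

The next lemma bounds the number of codes.

\begin{lemma}\label{count}
There is a function $\omega$ with $\omega(\vartheta)\to0$ as $\vartheta\to0$ such that, for every $l$, at most $e^{\omega(\vartheta)l}$ sequences $c\in\mathbb Z[i]^l$ satisfy $\sum_k\log(1+|c_k|)\leq\vartheta l$.
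\end{lemma}

\begin{proof}
For $s>2$ the number of such sequences is at most $e^{s\vartheta l}\big(\sum_{c\in\mathbb Z[i]}(1+|c|)^{-s}\big)^l$. The sum tends to $1$ as $s\to\infty$. Take $s=3+\vartheta^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
Let $U$ and $U'$ be the vectors of messages $j$ steps ahead of $uw$ and of $wu$. By \eqref{rec} they determine the messages fewer steps ahead. So it suffices to show, for every $j$, that
\begin{equation}\label{goal}
\E\phi(U)\psi(U')=\E\phi(U)\,\E\psi(U')
\end{equation}
whenever $\phi,\psi:\C^{q^j}\to[-1,1]$ are $1$-Lipschitz in the $\ell^1$ norm. The law of $X$ is invariant under the automorphisms of either side of the edge separately. By averaging, we may assume that $\phi$ and $\psi$ are invariant under the automorphisms of the rooted $q$-ary tree.

\emph{Choice of parameters.} Fix $\eps\in(0,1)$ and put $c_0=\eps^2/256$. By Corollary \ref{moment}, $\E\log(1+|X_o|)<\infty$. We make the following choices in order.
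\begin{itemize}
\item Choose $T\geq1$ and $\vartheta_1>\E\log(1+|X_o|/T)$ with $2\omega(\vartheta_1)\leq c_0/3$.
\item Choose $\kappa$ with $C_0\kappa T\leq\eps$, and take $R,\tau_0$ from Lemma \ref{decode}.
\item Choose $\gamma>0$ so small that, when $\lceil\gamma n\rceil$ uniformly chosen edges of a large graph satisfying (R1) are cut, the expected fraction of half-edges in $F$ that are not $R$-isolated is at most $\eps/2$. Put $N=2\lceil\gamma n\rceil$ and $\tau=\tau_0\sqrt\gamma$.
\item Choose $\vartheta_2>0$ with $\omega(\vartheta_2)\leq c_0\gamma/3$. Then choose $K$ so large that replacing $X$ by $[X]_K$ changes each of the three expectations in \eqref{goal} by at most $\eps$, and
\[\E\log\Big(1+\tau^{-1}\Big|\lambda[X_o]_K-\sum_{w\sim o}[X_w]_K\Big|\Big)<\vartheta_2 .\]
This is possible by dominated convergence.
\end{itemize}
Take $\Omega_n$ and $x=x(G)$ as in \eqref{omega}. We regard $\Omega_n$ as a set of matchings, and as such it has probability bounded away from $0$. Call a code \emph{short} if its first part satisfies the condition of Lemma \ref{count} with $(\vartheta_1,2N)$, its second part satisfies it with $(\vartheta_2,n)$, and its third part has modulus at most $Kn$. For a given $F$ there are $O(n^2e^{c_0N/2})$ short codes.

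Now let $\pi$ be a uniform matching and cut $\lceil\gamma n\rceil$ uniformly chosen edges. We consider two events. A bar denotes the average over $h\in F$.

\emph{The first event.} Condition on any $\pi\in\Omega_n$. For large $n$, the following hold together with probability at least $1/3$:
\begin{itemize}
\item at most $\eps N$ half-edges in $F$ are not $R$-isolated;
\item the code of $(\pi,F,x)$ is short;
\item the averages $\overline{\phi(M_h(x))}$, $\overline{\psi(M_h(x))}$ and $\overline{\phi(M_h(x))\psi(M_{\pi h}(x))}$ are within $4\eps$ of the corresponding expectations in \eqref{goal}.
\end{itemize}
Indeed, the first item follows from Markov's inequality. The others follow from \eqref{omega} and the law of large numbers for sampling edges, because on isolated half-edges $M_h$ can be computed in the uncut graph. So the event that $\pi\in\Omega_n$ and these three statements hold has probability bounded away from $0$.

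\emph{The second event.} For every cut graph $\Gamma$ and every short code, fix a matching $\pi^*\in\Omega_n$ that extends $\Gamma$ and whose vector $x^*$ has this code, if such a matching exists. Conditioned on $\Gamma$, the numbers $\phi_h=\phi(M_h(x^*))$ and $\psi_h=\psi(M_h(x^*))$ are deterministic, while $\pi|_F$ is a uniform perfect matching of $F$. The expectation of $\overline{\phi_h\psi_{\pi h}}$ is $\overline{\phi_h}\cdot\overline{\psi_h}+O(1/N)$. Applying \eqref{azuma} to $\sum_h\phi_h\psi_{\pi h}$ with $b=8$, we see that
\begin{equation}\label{prod}
\big|\,\overline{\phi_h\psi_{\pi h}}-\overline{\phi_h}\cdot\overline{\psi_h}\,\big|\leq\eps
\end{equation}
fails with probability at most $2e^{-c_0N}$. By the union bound, with probability tending to $1$, inequality \eqref{prod} holds for all short codes simultaneously.

For large $n$ the two events intersect. Take $(\pi,F)$ in the intersection, and let $x^*$ be the vector fixed above for its cut graph and for the code of $(\pi,F,x)$. Lemma \ref{decode} gives
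\[\overline{|\phi(M_h(x))-\phi_h|}\leq3\eps,\qquad\overline{|\psi(M_h(x))-\psi_h|}\leq3\eps .\]
Together with \eqref{prod} and the first event, this shows that the two sides of \eqref{goal} differ by at most an absolute constant times $\eps$. As $\eps$ was arbitrary, they are equal.
\end{proof}

\section{Entropy inequality without second moments}\label{ch:entr}

From now on $\lambda\in I$, all processes are real, and $\Psi=\Psi_\lambda$. We write $\H$ for Shannon entropy and $\D$ for differential entropy. Let $C$ be the star formed by $o$ and its neighbors $1,\dots,d$, and let $e=\{o,1\}$. For a process $W$, let $\Pi W$ be the orthogonal projection of $(W_1,\dots,W_d)$ to the hyperplane of vectors with sum $0$. Put
\[\mathcal D(W)=\D(W_o,\Pi W)-\frac d2\D(W_e),\]
where the first entropy is taken in dimension $d$. This quantity is unchanged when $W$ is rescaled.

\begin{theorem}\label{entr}
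Let $X$ be a typical eigenvector process with eigenvalue $\lambda\in I$, independent of $\Psi$. Then $\mathcal D(X+\sqrt t\,\Psi)\geq\mathcal D(\Psi)$ for every $t>0$.
\end{theorem}

We start with the first moment bound of \cite{BS2}, and include its short proof.

\begin{lemma}\label{firstmoment}
Let $Z$ be an invariant process with values in a finite set, and let $\eps>0$. There is $\eps'>0$ such that, with probability tending to $1$, at most
\[\exp\Big(n\Big(\H(Z_C)-\frac d2\H(Z_e)+\eps\Big)\Big)\]
colorings $c$ of $G$ have the property that the marginal of $\distr^*(c,G)$ on $C$ is within total variation distance $\eps'$ of $Z_C$.
\end{lemma}

\begin{proof}
In the configuration model, record for each vertex its color and the colors at the far ends of its $d$ half-edges. Symmetrizing over the order of the half-edges does not decrease entropy. So the number of arrays of records that can occur is at most $\exp(n(\H(Z_C)+o(1)))$, where $o(1)$ is small when $\eps'$ is small and $n$ is large. Fix an array, and let $m_{ab}=m_{ba}$ be the number of half-edges with color $a$ at the near end and $b$ at the far end. The matching is compatible with the array with probability
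\[\frac{\prod_{a<b}m_{ab}!\,\prod_a(m_{aa}-1)!!}{(dn-1)!!}=\exp\Big(-\frac{dn}2\big(\H(Z_e)+o(1)\big)\Big),\]
or with probability $0$ if some $m_{aa}$ is odd. Now use Markov's inequality.
\end{proof}

\begin{lemma}\label{noise}
Let $X$ be typical with $\E|X_o|^\beta<\infty$ for some $\beta>0$. Let $g$ be continuous and positive on $[-d,d]$, and let $\xi$ be the centered Gaussian process with covariance operator $g(A_T)$, independent of $X$. Then $W=X+\xi$ satisfies
\[\D(W_C)-\frac d2\D(W_e)\geq\frac12\int\log(2\pi eg)\,d\rho .\]
\end{lemma}

\begin{proof}
By Lemma \ref{entcont} we may replace $X$ by $[X]_K$ and let $K\to\infty$ at the end. Take graphs $G_n\in\Omega_n$ as in \eqref{omega}, and put
\[z=x(G_n)+g(A)^{1/2}\zeta,\]
where $\zeta$ is a standard Gaussian vector. Then $\distr^*(z,G_n)\to W$ in probability. Indeed, if $g^{1/2}$ is a polynomial, this follows from (R1) and Chebyshev's inequality, since the noise has a finite range of dependence. The general case follows by approximating $g^{1/2}$ uniformly. Also, by (R1),
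\[\frac1n\D(z)=\frac1{2n}\log\det\big(2\pi eg(A)\big)\to\frac12\int\log(2\pi eg)\,d\rho .\]

Fix $\tau>0$ and an integer $M$. Let $c_u=\lfloor z_u/\tau\rfloor$, let $c'=[c]_M$ coordinatewise, and let $Z=[\lfloor W/\tau\rfloor]_M$. We have $\H(c)\geq\D(z)-n\log\tau$. The variables $z_u$ are Gaussian with bounded means and variances, so $\H(c_u-c'_u)\leq o_M(1)$ uniformly in $u$ and $n$, where $o_M(1)\to0$ as $M\to\infty$. Hence
\[\H(c')\geq\D(z)-n\log\tau-n\,o_M(1).\]
For any $\eps>0$ we can choose the graphs $G_n$ to satisfy Lemma \ref{firstmoment} for $Z$. With probability tending to $1$, the coloring $c'$ is one of those counted there, and it takes at most $(2M+1)^n$ values altogether. So $\H(c')\leq n(\H(Z_C)-\frac d2\H(Z_e)+\eps+o(1))$. Letting $n\to\infty$, $\eps\to0$ and $M\to\infty$, we obtain
\[\H\big(\lfloor W_C/\tau\rfloor\big)-\frac d2\H\big(\lfloor W_e/\tau\rfloor\big)\geq\frac12\int\log(2\pi eg)\,d\rho-\log\tau .\]
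For $S=C$ and $S=e$ the vector $W_S$ has a bounded continuous density with Gaussian tails. Therefore $\H(\lfloor W_S/\tau\rfloor)+|S|\log\tau\to\D(W_S)$ as $\tau\to0$. Since $|C|-\frac d2|e|=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entr}]
By Corollary \ref{moment} we can apply Lemma \ref{noise}. We take
\[g(y)=\frac{s}{(y-\lambda)^2+\eta^2},\]
where $\eta>0$ and $s=s(\eta)$ is determined by $\int g\,d\rho=t$. Since $\int(y-\lambda)^{-2}d\rho(y)=\infty$ for every $\lambda\in I$, we have $s\to0$ as $\eta\to0$. Moreover $\int(y-\lambda)^2g\,d\rho\leq s$. So the measure $g\rho$ converges to $t\delta_\lambda$, and the covariance matrix of $\xi_C$ converges to that of $\sqrt t\,\Psi_C$.

Let $r=\sum_iW_i-\lambda W_o$. As $X$ satisfies the eigenvector equation, $r$ depends only on $\xi$, and it is Gaussian with variance at most $s$. The linear map $W_C\mapsto(W_o,\Pi W,r/\sqrt d)$ preserves volume, so
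\[\D(W_C)\leq\D(W_o,\Pi W)+\frac12\log(2\pi es/d).\]
The terms containing $s$ cancel in Lemma \ref{noise}, and we get
\[\mathcal D(X+\xi)\geq\frac12\log d-\int\log|y-\lambda-i\eta|\,d\rho(y).\]
Let $\eta\to0$. By Lemma \ref{entcont} and \eqref{logpot},
\[\mathcal D(X+\sqrt t\,\Psi)\geq\frac q2\log\frac dq+\frac{d-2}4\log\Big(1-\frac{\lambda^2}{d^2}\Big).\]
The right side equals $\mathcal D(\Psi)$. Indeed, $\Psi_e$ has covariance determinant $1-\lambda^2/d^2$. The vector $\Pi\Psi$ is independent of $\Psi_o$, and its covariance is $\frac dq(1-\lambda^2/d^2)$ times the identity in dimension $q$.
\end{proof}

\section{Heat flow and the end of the proof}\label{ch:heat}

\begin{theorem}\label{finitevar}
Every real typical eigenvector process with eigenvalue $\lambda\in I$ has finite variance.
\end{theorem}

We first choose coordinates in which $\Psi_C$ is standard Gaussian. Write $\lambda/d=\cos2\varphi$ with $0<\varphi<\pi/2$. In $\R^d$ take a unit vector $w_0$, and unit vectors $s_1,\dots,s_d\perp w_0$ that form a regular simplex centered at the origin. Let $u_i(\psi)=\cos\psi\,w_0+\sin\psi\,s_i$ and
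\[w_i=u_i(2\varphi),\qquad a_i=u_i(\varphi+\pi/4),\qquad b_i=u_i(\varphi-\pi/4)\qquad(1\leq i\leq d).\]
For $x\in\R^d$ put $x_i=\langle w_i,x\rangle$ for $0\leq i\leq d$. This identifies $\R^d$ with the solutions of $x_1+\dots+x_d=\lambda x_0$, and it takes the standard Gaussian law to the law of $\Psi_C$. Since $d\geq3$, the triple $(x_0,x_1,x_2)$ can take arbitrary values.

The vectors $a_i,b_i$ form an orthonormal basis of the plane spanned by $w_0$ and $w_i$. The reflection of this plane that exchanges $w_0$ and $w_i$ also exchanges $a_i$ and $b_i$. We write $y_i=\langle a_i,x\rangle$ and $z_i=\langle b_i,x\rangle$. The following identity is from \cite{BS}.

\begin{lemma}\label{frame}
There is $\kappa\in(0,1]$ such that $|x|^2=\sum_{i=1}^d\big(\kappa y_i^2+(1-\kappa)z_i^2\big)$ for all $x\in\R^d$. If $\kappa=1$, then $a_1,\dots,a_d$ is an orthonormal basis and $z_i=\pm q^{-1/2}\sum_{j\neq i}y_j$, with the same sign for all $i$.
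\end{lemma}

\begin{proof}
We have
\[\sum_i\langle u_i(\psi),x\rangle^2=d\cos^2\psi\;x_0^2+\frac dq\sin^2\psi\;(|x|^2-x_0^2).\]
The values of $\cos^2\psi$ for $a_i$ and $b_i$ are $(1-\sin2\varphi)/2$ and $(1+\sin2\varphi)/2$. The second exceeds $1/d$. The first is at most $1/d$, because $\lambda^2\leq4q$. Choose $\kappa$ so that the weighted average of the two values is $1/d$.

If $\kappa=1$, the identity says that the $d$ vectors $a_i$ are orthonormal. The unit vector $b_i$ is orthogonal to $a_i$, and $\langle b_i,a_j\rangle$ is the same for all pairs $i\neq j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finitevar}]
In these coordinates the restriction of $X+\sqrt t\,\Psi$ to $C$ is $\mathbf W_t=\mathbf X+\sqrt t\,\zeta$, where $\zeta$ is standard Gaussian and independent of $\mathbf X$. Let $f=f_t$ be the density of $\mathbf W_t$. Let $\mathbf E_t$ be the pair $(y_1,z_1)$ evaluated at $\mathbf W_t$, and let $\ell=\ell_t$ be the logarithm of its density. Both $\log f$ and $\ell$ are smooth, jointly in space and in $t>0$. By invariance, the pair $(y_i,z_i)$ has the same law for every $i$, and $\ell(y,z)=\ell(z,y)$. Put
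\[\Delta(t)=\D(\mathbf W_t)-\frac d2\D(\mathbf E_t).\]
This differs from $\mathcal D(X+\sqrt t\,\Psi)$ by a constant depending only on $d$ and $\lambda$, and it vanishes if $X=0$. So Theorem \ref{entr} says that $\Delta(t)\geq0$. Rescaling by $t^{-1/2}$ and using Lemma \ref{entcont}, we see that $\Delta(t)\to0$ as $t\to\infty$.

Let $\mathcal J$ denote Fisher information. Under the law of $\mathbf W_t$, the conditional expectations of $\partial_{a_i}\log f$ and $\partial_{b_i}\log f$ given $(y_i,z_i)$ are $\ell_y(y_i,z_i)$ and $\ell_z(y_i,z_i)$. By symmetry, each of these has second moment $\mathcal J(\mathbf E_t)/2$. Applying Lemma \ref{frame} to $\nabla\log f$ gives
\begin{multline}\label{fisher}
\mathcal J(\mathbf W_t)-\frac d2\mathcal J(\mathbf E_t)=\sum_{i=1}^d\Big(\kappa\,\E\big(\partial_{a_i}\log f-\ell_y(y_i,z_i)\big)^2\\
+(1-\kappa)\,\E\big(\partial_{b_i}\log f-\ell_z(y_i,z_i)\big)^2\Big).
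\end{multline}
By Lemma \ref{debruijn}, $\Delta$ is nondecreasing. Being nonnegative with limit $0$, it vanishes identically. So \eqref{fisher} is zero for almost every $t$. By continuity, for all $t>0$, all $x$ and all $i$,
\begin{equation}\label{eqcase}
\partial_{a_i}\log f=\ell_y(y_i,z_i),\qquad\text{and if }\kappa<1\text{, also}\qquad\partial_{b_i}\log f=\ell_z(y_i,z_i).
\end{equation}
It suffices to show that $X_o+\sqrt t\,\Psi_o$ has finite variance for one $t$, since then so does its independent summand $X_o$.

\emph{The case $\kappa<1$.} By \eqref{eqcase} and the symmetry of $\ell$, there is a smooth function $F$ such that
\[\partial_{w_0}\log f=F(x_0,x_i),\qquad\partial_{w_i}\log f=F(x_i,x_0)\qquad(1\leq i\leq d).\]
Thus $F(x_0,x_1)=F(x_0,x_2)$ for arbitrary $x_0,x_1,x_2$, and $F$ depends only on its first argument. Since $\sum_{i\geq1}w_i=\lambda w_0$, we get
\[F(x_1)+\dots+F(x_d)=\lambda F(x_0)\qquad\text{whenever}\qquad x_1+\dots+x_d=\lambda x_0 .\]
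Varying $x_1$ and $x_2$ with their sum fixed gives $F'(x_1)=F'(x_2)$, so $F$ is affine. Hence $\nabla\log f$ is affine and $\mathbf W_t$ is Gaussian.

\emph{The case $\kappa=1$.} Now $y_1,\dots,y_d$ are orthonormal coordinates. Differentiating \eqref{eqcase} gives
\begin{equation}\label{mixed}
\partial_{a_j}\partial_{a_i}\log f=\pm q^{-1/2}\ell_{yz}(y_i,z_i)\qquad(j\neq i).
\end{equation}
Therefore $\ell_{yz}(y_1,z_1)=\ell_{yz}(y_2,z_2)$. As before, this means that $\ell_{yz}(y_1,z_1)$, viewed as a function of $(x_0,x_1)$, does not depend on $x_1$. It is also symmetric in $x_0$ and $x_1$, so it is a constant $k(t)$. The heat equation for $e^\ell$ reads $2\partial_t\ell=\ell_{yy}+\ell_{zz}+\ell_y^2+\ell_z^2$. Applying $\partial_y\partial_z$ yields
\[k'(t)=k(t)\,(\ell_{yy}+\ell_{zz}).\]

Fix $t$. If $k(t)\neq0$, then $\ell_{yy}+\ell_{zz}$ is constant. The first term depends only on $y$ and the second only on $z$, so both are constant. Hence $\ell$ is quadratic and $\mathbf E_t$ is Gaussian.

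If $k(t)=0$, then by \eqref{mixed} the coordinates $y_i$ of $\mathbf W_t$ are independent. They are identically distributed, and $z_1=\pm q^{-1/2}(y_2+\dots+y_d)$ has the same law as $y_1$. We finish as in P\'olya's characterization of the normal law \cite{Po}. The characteristic function $\chi\geq0$ of $y_1-y_2$ satisfies $\chi(s)=\chi(sq^{-j/2})^{q^j}$ for all $j$. For a small $s>0$ this gives
\[q^j\big(1-\chi(sq^{-j/2})\big)\leq-\log\chi(s)<\infty.\]
By Fatou's lemma $\E(y_1-y_2)^2<\infty$, and so $\mathbf W_t$ has finite variance.
\end{proof}

\begin{proof}[Proof of Theorems \ref{limit} and \ref{main}]
We saw in Chapter \ref{ch:tree} that every wave is a weak limit of factor of i.i.d.\ processes, and that such limits are typical. Let $X$ be a typical eigenvector process. If $\lambda\notin I$, then $X$ is a $\lambda$-wave by Theorem \ref{indep}. If $\lambda\in I$, then $X$ has finite variance by Theorem \ref{finitevar}, and it has mean $0$ because $\lambda\neq d$. So either $X=0$, or Theorem A applies to a multiple of $X$. In both cases $X$ has the law of $\sigma\Psi_\lambda$. This proves Theorem \ref{limit}, and Proposition \ref{reduction} gives Theorem \ref{main}.
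\end{proof}

\section{Appendix: Gaussian smoothing of heavy-tailed variables}

Sums in this appendix are sums of independent random vectors in $\R^N$, and $\beta>0$.

\begin{lemma}\label{entcont}
Suppose that $Z_k\to Z$ in law and $\sup_k\E|Z_k|^\beta<\infty$. Let $\xi_k,\xi$ be centered Gaussian vectors such that the covariance of $\xi_k$ converges to that of $\xi$, which is positive definite. Then $\D(Z_k+\xi_k)\to\D(Z+\xi)$, and the limit is finite.
\end{lemma}

\begin{proof}
For large $k$ the densities $f_k$ of $Z_k+\xi_k$ are bounded by a constant $B\geq1$, and they converge pointwise to the density of $Z+\xi$. So the entropy integrals converge over every ball. The inequality $-y\log y\leq ys+e^{-s}$, with $s=|x|^{\beta/2}$, gives
\[|f_k\log f_k|\leq f_k\log B+f_k|x|^{\beta/2}+e^{-|x|^{\beta/2}} .\]
By the moment bound, the integral of the right side over $\{|x|>R\}$ tends to $0$ as $R\to\infty$, uniformly in $k$.
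\end{proof}

\begin{lemma}\label{debruijn}
Let $\E|Z|^\beta<\infty$, let $\zeta$ be standard Gaussian, and let $f_t$ be the density of $Z+\sqrt t\,\zeta$. Then $\mathcal J(f_t)=\int|\nabla f_t|^2/f_t\leq N/t$, and for $0<t_1<t_2$,
\[\D(f_{t_2})-\D(f_{t_1})=\frac12\int_{t_1}^{t_2}\mathcal J(f_t)\,dt .\]
\end{lemma}

\begin{proof}
For bounded $Z$ this is de Bruijn's identity \cite{CT}. Apply it to the truncations $[Z]_K$, with densities $f_{t,K}$. The left side converges by Lemma \ref{entcont}. Let $\gamma_t$ be the density of $\sqrt t\,\zeta$. By the Cauchy--Schwarz inequality,
\[\frac{|\nabla f_{t,K}(x)|^2}{f_{t,K}(x)}\leq t^{-2}\,\E\Big(|x-[Z]_K|^2\,\gamma_t(x-[Z]_K)\Big).\]
Both sides converge pointwise as $K\to\infty$. The right side and its limit both have integral $N/t$. By the generalized dominated convergence theorem, $\mathcal J(f_{t,K})\to\mathcal J(f_t)$. All these quantities are at most $N/t$, so the integrals over $t$ converge too.
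\end{proof}

\end{document}
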